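\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\LL}{\mathbb L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\fF}{\mathfrak F}
\newcommand{\sV}{\mathsf V}
\newcommand{\OC}{\mathcal{OC}}
\newcommand{\msh}{\mu\mathrm{sh}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fun}{Fun}
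\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\fib}{fib}

\title[Diophantine equations and symplectic homology]{Diophantine equations and the growth rate of symplectic homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every sufficiently large $n$ we show that each computable real number $\alpha\geq0$ is the growth rate of symplectic homology of a finite type Stein manifold diffeomorphic to $\R^{2n}$. The same holds for the upper limit of any computable sequence of non-negative rationals, so growth rates can be uncomputable. We also give examples whose growth is faster than every polynomial and slower than every exponential. These results are proved by constructing Stein manifolds whose symplectic homology counts the solutions of a given exponential Diophantine equation.
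\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a finite type Stein manifold with a trivialization of its canonical bundle, and let $H$ be a Hamiltonian on $X$ which is linear of slope one at infinity. The symplectic homology $SH(X)$ is the direct limit of the Floer groups $HF(xH)$ as $x\to\infty$. We always use rational coefficients. The \emph{growth function} $a_X(x)$ is the rank of the map $HF(xH)\to SH(X)$. It is well defined up to the relation $\asymp$, where $f\asymp g$ means that $f(x)\leq Cg(Cx)$ and $g(x)\leq Cf(Cx)$ for some $C$ and all large $x$. The \emph{growth rate} of $X$ is
\[\Gamma(X):=\varlimsup_{x\to\infty}\frac{\log a_X(x)}{\log x}\in\{-\infty\}\cup[0,\infty].\]

This invariant was introduced by Seidel \cite{Se}. McLean showed that it is at most $\dim_\C X$ for smooth affine varieties and that it is infinite for many cotangent bundles \cite{McL1}. In \cite{McL2} he used the difference between finite and infinite growth rate to show that the symplectomorphism problem for Stein structures on $\R^{2n}$ is undecidable.

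Two basic questions remain. Which numbers are growth rates? And must growth be either polynomially bounded or exponential? In every computation known to us $\Gamma$ is an integer or $\pm\infty$, and this dichotomy holds. We show that both patterns fail, already on a fixed Euclidean space. There is an integer $n_0$ for which the following two theorems are true.

\begin{theorem}\label{thm:rates}
Let $n\geq n_0$ and let $(\alpha_k)$ be a computable sequence of non-negative rational numbers. Then there is a finite type Stein manifold $X$ diffeomorphic to $\R^{2n}$ with $\Gamma(X)=\varlimsup_k\alpha_k$.
\end{theorem}

So $1/2$, $\pi$ and every other computable $\alpha\geq0$ occur in this one dimension. So do some numbers which cannot be computed even with an oracle for the halting problem (see \cite{ZW}).

\begin{theorem}\label{thm:functions}
Let $n\geq n_0$, and let $\alpha>0$ and $0<\beta<1$ be rational. Then there are finite type Stein manifolds $X,X'$ diffeomorphic to $\R^{2n}$ with
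\[a_X(x)\asymp x^\alpha,\qquad a_{X'}(x)\asymp\exp(x^\beta).\]
\end{theorem}

Both are special cases of a more general statement. An \emph{equation of type $(m,D)$} is an equation $P(v,\ell)=0$ in unknowns $v\in\Z^4$ and $\ell\in\Z^m$, where $P$ is a rational polynomial of degree at most $D$ in the quantities $v_i,\ell_j,2^{\ell_j},3^{\ell_j}$. We call it \emph{admissible} if there is a constant $C$ such that every solution satisfies
\[\log(1+|v|)+|\ell|\leq C(1+\ell_1).\]
Thus $\ell_1$ measures the size of a solution. Let $N_P(x)$ be the number of solutions with $\ell_1\leq x$.

\begin{theorem}\label{thm:dioph}
For each $(m,D)$ there is an integer $n(m,D)$ with the following property. For every admissible equation $P=0$ of type $(m,D)$ and every $n\geq n(m,D)$, there is a finite type Stein manifold $X_P$ diffeomorphic to $\R^{2n}$ with
\[a_{X_P}(x)\asymp 1+N_P(x).\]
\end{theorem}

\begin{corollary}\label{cor:general}
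In all three theorems, $\R^{2n}$ can be replaced by any finite type Stein manifold of complex dimension $n$ with trivial first Chern class.
\end{corollary}

\begin{proof}
Such a manifold has a flexible Weinstein structure with $c_1=0$ \cite{CE}, and this has vanishing symplectic homology \cite{MS}. Take its end connected sum with $X_P$ and apply \cite[Theorem 8.1]{McL2}.
\end{proof}

We do not know whether Theorem \ref{thm:rates} lists all possible growth rates. We have not estimated $n_0$, and we claim nothing for coefficient fields of positive characteristic.

Here is an outline of the proof of Theorem \ref{thm:dioph}.
\begin{enumerate}
\item We construct an algebra $B_P$ whose Hochschild cohomology has a bounded number of generators for each solution of $P=0$, and only finitely many others.
\item We realize Calabi--Yau completions of such algebras as wrapped Fukaya categories, in a dimension which does not depend on the coefficients of $P$.
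\item The Hochschild homology of a Calabi--Yau completion contains infinitely many further summands. We remove them by first tensoring with a fixed algebra $R$.
\item We show that the class attached to a solution has action comparable to $\ell_1$. One inequality comes from its degree and the other from the open-closed map.
\end{enumerate}

We now describe related work. Theorem \ref{thm:rates} is analogous to Meyerovitch's results on growth exponents of subshifts of finite type \cite{Me}. The idea of changing Floer theory by imposing algebraic relations through Lagrangian disks is due to Abouzaid and Seidel \cite{AS2} and was developed by Lazarev and Sylvan \cite{LS}. Efimov \cite{Ef} presented finite cell categories as quotients of categories with a full exceptional collection; our grid systems are a concrete version of this. Calabi--Yau completions are due to Keller \cite{Ke} and appear as wrapped categories of Milnor fibers in \cite{LU}. Our Weinstein domains are modelled on the skeleta in \cite{GS}. The relation between microlocalization and the Serre functor which we use is due to Kuo and Li \cite{KL1}. C\^ot\'e and Kartal \cite{CK} compare algebraic and Hamiltonian growth for wrapped Floer groups. The algebra $R$ was suggested by Inoue surfaces. An equation without solutions gives $SH$ of finite non-zero rank (compare \cite[Question 3]{Ga2}), and we use this degenerate case in the proof.

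Section \ref{sec:main} states the ingredients, constructs the algebras and deduces the theorems above. The ingredients are then proved one at a time in Sections \ref{sec:action}--\ref{sec:geometry}.

\section{The main argument}\label{sec:main}

\subsection{Algebras, grids and Fukaya categories}

All algebras are dg algebras over $\Q$, and all functors, limits and tensor products are derived. Let $\sV$ be the derived $\infty$-category of $\Q$ and $\Mod A$ that of left $A$-modules. The letter $C$ stands for a positive constant which may change from line to line.

An algebra is \emph{finite} if it is quasi-isomorphic to a free algebra on generators $x_1,\dots,x_N$, of any degrees, with each $dx_i$ in the subalgebra generated by the earlier ones. For a smooth algebra $A$ put $\Theta_A:=\Hom_{A^e}(A,A^e)$, so that $HH_*(A,\Theta_A)=HH^{-*}(A)$. The \emph{Calabi--Yau completion} is the tensor algebra
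\[\Pi_n(A):=T_A(\Theta_A[n-1]).\]
It is Morita invariant \cite{Ke}. If $M$ is an $A$-module, then $A[M]$ denotes the one-point extension $\left(\begin{smallmatrix}A&M\\0&\Q\end{smallmatrix}\right)$. Its modules are triples $(F,V,V\to\Hom_A(M,F))$ with $F\in\Mod A$ and $V\in\sV$.

\begin{defn}
A \emph{grid} of dimension $r$ is a poset $\cG=[m_1]\times\dots\times[m_r]$, where $[m]=\{0<\dots<m\}$. A \emph{cell} is a product of sets of the form $\{i\}$ or $\{i,i+1\}$. A \emph{grid system} is a set $\fF$ of cells in a grid.

Let $\cC(\fF)\subset\Fun(\cG,\sV)$ consist of the functors whose total fiber on each cell of $\fF$ is zero. Let $\kappa(\fF)$ be the free abelian group on $\cG$, modulo the alternating sum of the vertices of each cell of $\fF$.
\end{defn}

For a vertex the condition says that the functor vanishes there, and for an edge it says that the edge goes to an isomorphism. Grid systems can be multiplied, by taking all products of a cell of one system with a vertex of the other grid. The product has the tensor product of the two categories and the tensor product of the two groups $\kappa$.

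We write $\cW(X)$ for the wrapped Fukaya category. For a Weinstein domain $X$ of dimension $2n$, the open-closed map
\[\OC:HH_*(\cW(X))\to SH^{n-*}(X)\]
is an isomorphism (\cite[Theorem 1.1]{Ga1}, \cite[Theorem 1.4]{CDGG}). As is customary, we identify the standard chain models of $\cW(X)$, $SH$ and $\OC$. A particular model is needed only in Section \ref{sec:action}. We use the same letter for a domain and its completion.

\subsection{The ingredients}

\begin{theorem}\label{thm:realize}
Let $\fF$ be a grid system of dimension $r$ with $\cC(\fF)\simeq\Mod A\neq0$, and let $n\geq r+2$. Then there is a Weinstein domain $X$ of dimension $2n$, with stably trivialized tangent bundle, such that
\[\Perf\cW(X)\simeq\Perf\Pi_n(A),\qquad H^n(X;\Z)\cong\kappa(\fF).\]
\end{theorem}

We prove this in Section \ref{sec:geometry}. The next theorem is proved in Section \ref{sec:grids}.

\begin{theorem}\label{thm:grids}
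Let $A$ be a finite algebra.
\begin{enumerate}
\item There is a grid system with $\cC(\fF)\simeq\Mod A$. If $[A]=0$ in $K_0(\Perf A)$, then we can arrange that $\kappa(\fF)=0$.
\item Let $M',L,L'$ be perfect $A$-modules whose classes in $K_0(\Perf A)$ vanish, and let $W$ be a finite dimensional space of morphisms $L\to L'$. There is an $r$ such that, for every $f\in W$, the category $\Mod A[M'\oplus\cone f]$ is that of a grid system of dimension $r$.
\end{enumerate}
\end{theorem}

The link with growth is the following, which is proved in Section \ref{sec:action}.

\begin{theorem}\label{thm:action}
Let $X$ be a Weinstein domain with trivialized canonical bundle.
\begin{enumerate}
\item For large $x$ we have $a_X(x)\leq\sum_{|i|\leq Cx}\dim SH^i(X)$.
\item Suppose that $\Perf\cW(X)\simeq\Perf E$. Let $R\to E$ be a map of algebras, let $c\in HH_*(R,E)$, and let $t_1,\dots,t_b$ be cycles in $E$ which commute with $R$. Then there is a $C$ such that, for all $j$ and all $i_1,\dots,i_j$, the image of $c\cdot t_{i_1}\cdots t_{i_j}$ in $HH_*(E)\cong SH(X)$ comes from $HF(xH)$ for some $x\leq C(j+1)$.
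\end{enumerate}
\end{theorem}

\subsection{Construction of the algebras}\label{sec:construction}

Let $\K=\Q(\sqrt5)$ and $\varrho=(3+\sqrt5)/2$. Let $\Sigma\cong\Z^2\rtimes\Z$ be the group of transformations
\[(x,w)\mapsto(\varrho^lx+a,\,w+l),\qquad a\in\Z[\varrho],\ l\in\Z,\]
of $\K^2$. We regard $R:=\K[x,w]\rtimes\Sigma$ as an algebra over $\Q$.

\begin{lemma}\label{lem:R}
The algebra $R':=\End(\Q\oplus\Q[1])\otimes R$ is finite. The group $HH_*(R,\Theta_R^{\otimes j})$ is finite dimensional for $j=0,1$ and zero for $j\geq2$.
\end{lemma}

Now fix $(m,D)$ with $D\geq1$. Put $\phi=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)^{\oplus2}$ and
\[G:=(\Z^4\rtimes_\phi\Z)\times\Z^m,\]
with coordinates $(v,\ell_0,\ell)$. We identify solutions of $P=0$ with the zeros of the function $\tilde P:=P^2+\ell_0^2$ on $G$. The subgroup $\Z^4$ is exponentially distorted, so a solution of an admissible equation has word length at most $C(1+\ell_1)$.

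Let $W$ be the space of functions on $G$ which are polynomials of degree at most $2D$ in $v_i,\ell_0,\ell_j,2^{\ell_j},3^{\ell_j}$. It is finite dimensional, it is invariant under left translation, and it contains $\tilde P$. Let $\mathbb P=\operatorname{Proj}\operatorname{Sym}W$ and let $p\in\mathbb P$ be evaluation at the identity. Then $gp$ lies on the hyperplane $\tilde P=0$ exactly when $g$ is a solution. Let $\cA$ be the Beilinson algebra of $\cO,\cO(1),\dots,\cO(\dim\mathbb P)$. The group $G$ acts on $\cA$ fixing the vertex idempotents, and we identify $\Perf\cA$ with $\Perf\mathbb P$.

Put $e=m+5$. Left multiplication on $G=\Z^e$ extends to an affine action $z\mapsto L_gz+b_g$ on $\Q^e$, where $b_g$ is the coordinate vector of $g$. Since $\phi$ preserves a symplectic form, there is an invertible matrix $J$ with $JL_g=L_g^{-T}J$ for all $g$. Hence
\[(z,\zeta)\mapsto(L_gz+b_g,\ L_g^{-T}\zeta+Jb_g)\]
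is an affine symplectic action. It induces an action on the Weyl algebra $\cD$ with generators $z_1,\dots,z_e,\partial_1,\dots,\partial_e$. Let $\delta=\cD/\sum\cD z_i$ and $\delta'=\cD/\sum\cD\partial_i$.

Define
\[A_0:=\cA\otimes\cD,\qquad A:=A_0\rtimes G,\]
where $g\in G$ has degree $2\ell_1(g)$. Define $A_0$-modules
\[N_1:=\cO_p\otimes\delta,\qquad N_2:=\cone\big(\tilde P:\cO\to\cO(1)\big)\otimes\delta',\]
and let $M_i:=A\otimes_{A_0}N_i$. Finally put
\[M:=(M_1\oplus M_2)\otimes(\Q\oplus\Q[1]),\qquad B_P:=A[M].\]
The factors $\Q\oplus\Q[1]$ in $R'$ and $M$ serve only to make classes in $K_0$ vanish.

\begin{lemma}\label{lem:B}
The algebra $A$ is finite. If $P=0$ is admissible, then $B=B_P$ has the following properties.
\begin{enumerate}
\item $HH_*(B)$ is finite dimensional.
\item $\sum_{|i|\leq x}\dim HH^i(B)\leq C(1+N_P(x+C))$.
\item There are $\xi\in H_*(\Theta_B)$ and $y\in B$ such that the classes of $\xi\cdot gy$ in $HH_*(B,\Theta_B)$, as $g$ runs over the solutions, have a finite dimensional space of linear relations.
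\end{enumerate}
\end{lemma}

Lemmas \ref{lem:R} and \ref{lem:B} are proved in Section \ref{sec:hochschild}.

\subsection{Proof of the counting theorem}

\begin{proof}[Proof of Theorem \ref{thm:dioph}]
\emph{Step 1: the domain.} The algebra $R'$ is Morita equivalent to $R$, and $[R']=0$ in $K_0$. By Theorem \ref{thm:grids}(1), $\Mod R$ is the category of a grid system with $\kappa=0$. By Theorem \ref{thm:grids}(2), $\Mod B_P$ is the category of a grid system whose dimension depends only on $(m,D)$. Apply Theorem \ref{thm:realize} to their product. For every $n_1$ beyond a bound depending only on $(m,D)$, we obtain a Weinstein domain $X$ of dimension $2n_1$ with $H^{n_1}(X;\Z)=0$ and
\[\Perf\cW(X)\simeq\Perf\Pi,\qquad\Pi:=\Pi_{n_1}(R\otimes B_P).\]

\emph{Step 2: the upper bound.} Write $B=B_P$. For a tensor algebra $T=T_S(N)$ there is a triangle of bimodules $T\otimes_SN\otimes_ST\to T\otimes_ST\to T$. So the Hochschild complex of $T$ splits according to the number $j$ of factors of $N$. The summand with $j=0$ is the Hochschild complex of $S$. For $j\geq1$ the summand is the cone of $1-\tau$ on the Hochschild complex of $S$ with coefficients in $N^{\otimes j}$. Here $\tau$ is the cyclic permutation, which is the identity for $j=1$.

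In our case $\Theta_{R\otimes B}=\Theta_R\otimes\Theta_B$. By the K\"unneth formula and Lemma \ref{lem:R}, the summands with $j\geq2$ vanish. Up to fixed shifts of degree we get
\begin{equation}\label{eq:SH}
SH(X)\cong HH_*(R)\otimes HH_*(B)\ \oplus\ \big(HH^*(R)\otimes HH^*(B)\big)^{\oplus2}.
\end{equation}
This is non-zero, because Hochschild cohomology contains a unit. Lemma \ref{lem:B} and Theorem \ref{thm:action}(1) give $a_X(x)\leq C(1+N_P(Cx))$.

\emph{Step 3: the lower bound.} Let $1_R\in HH_*(R,\Theta_R)=HH^{-*}(R)$ be the unit. Put
\[c:=1_R\otimes\xi\in HH_*(R,\Theta_R\otimes\Theta_B).\]
Up to shift this group is a summand of $HH_*(R,\Pi)$. Apply Theorem \ref{thm:action}(2), taking for the $t_i$ the element $y$ and a finite symmetric generating set of $G$. These lie in $1\otimes B$, so they commute with $R$.

A solution $g$ has word length at most $C(1+\ell_1(g))$. Hence the class $1_R\otimes[\xi\cdot gy]$ in \eqref{eq:SH} comes from $HF(xH)$ with $x\leq C(1+\ell_1(g))$. By Lemma \ref{lem:B}(3), $a_X(x)\geq N_P(x/C)-C$ for large $x$. Since $SH(X)\neq0$, we conclude that $a_X\asymp1+N_P$.

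\emph{Step 4: the topology.} Carry out Steps 1 and 2 with $\Q$ in place of $B_P$. This gives a fixed domain $X_0$ of dimension $2n_2$ with $H^{n_2}(X_0;\Z)=0$ and $0<\dim SH(X_0)<\infty$. Let $Y=X\times X_0$ and $n=n_1+n_2$. The filtered directed system of a product is the tensor product of those of its factors \cite[Theorem 4.1]{McL2}, so $a_Y\asymp a_X$. Also $H^i(Y;\Z)=0$ for $i\geq n-1$.

Let $j\leq n-1$. Every class in $\pi_{j-1}(Y)$ comes from $\partial Y$. By the $h$-principle for subcritical isotropic embeddings \cite[Chapter 7]{CE}, it can be killed by a Weinstein $j$-handle over which the stable trivialization of $TY$ extends. Attach handles of index at most $n-2$ to make $Y$ connected and $(n-3)$-connected. We still have $H^i(Y;\Z)=0$ for $i\geq n-1$. So the reduced homology is now free and concentrated in degree $n-2$. Kill a basis with handles of index $n-1$.

The result is contractible with simply connected boundary, so it is a ball by the $h$-cobordism theorem. Its completion $X_P$ is symplectomorphic to a finite type Stein manifold \cite{CE}. All the handles were subcritical, and such handles preserve the isomorphism class of the filtered directed system \cite[Theorem 8.1]{McL2}. Hence $a_{X_P}\asymp1+N_P$.
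\end{proof}

\subsection{Proof of the results on growth rates}

A system of equations becomes one equation by summing squares. Extra unknowns can be added and set to zero. So it suffices to use systems with a bounded number of unknowns and bounded degree. By Jacobi's four square theorem, $|v|^2=3^k$ has between $8\cdot3^k$ and $12\cdot3^k$ solutions $v\in\Z^4$ for each $k\geq0$.

\begin{proof}[Proof of Theorem \ref{thm:functions}]
For $\alpha=p/q$ with $p,q\geq1$, use
\[e_1=qs,\quad e_2=ps,\quad\ell_1=3^{e_1},\quad|v|^2=3^{e_2}.\]
Integrality forces $s\geq0$. The system is admissible and $N_P\asymp x^\alpha$. For $\beta=p/q$ with $1\leq p<q$, use
\[e_1=qs,\quad e_2=ps,\quad\ell_1=2^{e_1},\quad e_3=2^{e_2},\quad|v|^2=3^{e_3}.\]
This is admissible since $p<q$, and $N_P\asymp\exp(x^\beta)$. In both systems $p$ and $q$ occur only as coefficients.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rates}]
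We use Matiyasevich's theorem on single-fold representations \cite{Mat,JM}. It says that for each recursively enumerable set $\mathfrak M\subset\N^b$ there is an integer polynomial $Q$ such that
\[Q(a,x_1,\dots,x_h,2^{x_1},\dots,2^{x_h})=0\]
has exactly one solution $x\in\N^h$ if $a\in\mathfrak M$, and none if $a\in\N^b\setminus\mathfrak M$. Apply it once and for all to the set of $(i,k,p,q)$ such that $q\geq1$ and the $i$-th program outputs $(p,q)$ on input $k$.

Let $i$ be a program which outputs $(p_k,q_k)$ with $\alpha_k=p_k/q_k$, and substitute this constant into $Q$. For each of the unknowns $u\in\{k,p,q,x_1,\dots,x_h\}$ add an unknown $u'$ and the equation $u'=2^u$. Over $\Z$ this says exactly that $u\geq0$. Let $z$ be the vector of all the unknowns so far. There is exactly one integer solution $z$ for each $k\in\N$. Now add the equations
\[s=1+|z|^2,\quad e_1=qs,\quad e_2=ps,\quad\ell_1=3^{e_1},\quad|v|^2=3^{e_2}.\]
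The type of this system does not depend on $i$. It is admissible, because $\ell_1\geq3^s$, while $\log|v|$ and the remaining unknowns are $O(s^2)$.

Let $T_k\geq3^k$ be the value of $\ell_1$ belonging to $k$. Then
\[8\sum_{T_k\leq x}T_k^{\alpha_k}\leq N_P(x)\leq12\sum_{T_k\leq x}T_k^{\alpha_k},\]
and the sum has at most $1+\log_3x$ terms. Therefore $\varlimsup\log N_P(x)/\log x=\varlimsup\alpha_k$. Now apply Theorem \ref{thm:dioph}.
\end{proof}

\begin{remark}
Growth functions can oscillate enough to make $\Gamma$ non-additive. For $i=0,1$ consider
\[u=2^j,\quad k=2j+i,\quad e_1=k^2,\quad e_2=2^{e_1},\quad\ell_1=3^{e_2},\quad|v|^2=3^{e_2}.\]
Each of the two manifolds has growth rate $1$. Their growth functions jump at the alternating scales $T_k=3^{2^{k^2}}$, and $T_{k-1}=T_k^{o(1)}$. So their product also has growth rate $1$. The additivity stated in \cite[Theorem 2.2]{McL2} therefore needs a hypothesis, for instance that one of the two upper limits is a limit. The isomorphism of directed systems \cite[Theorem 4.1]{McL2} which we used is not affected.
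\end{remark}

\section{Action estimates}\label{sec:action}

\begin{proof}[Proof of Theorem \ref{thm:action}]
(1) Choose a non-degenerate contact form on $\partial X$. The group $HF(xH)$ is computed by a complex generated by interior critical points and two generators for each Reeb orbit of period at most $x$. The linearized Reeb flow has bounded speed, since $\partial X$ is compact. So an orbit of period $T$ has index $O(1+T)$ with respect to the given trivialization. Thus $HF(xH)$ is supported in degrees $|i|\leq Cx$.

(2) We use the telescope model of \cite{AS1}, with the open-closed map constructed in \cite{RS}. The morphism complexes and the symplectic cochain complex have the form
\[\bigoplus_{w\geq1}\big(CF(wH)\oplus q\,CF(wH)\big).\]
Give $CF(wH)$ \emph{level} $w$ and $q\,CF(wH)$ level $w+1$. Symplectic cochains of level at most $w$ form a subcomplex which computes $HF(wH)$. The operations $\mu^d$ and the components of $\OC$ count weighted popsicles. The weight of the output is the sum of the input weights plus the number of sprinkles, which is at most the number of inputs. So each operation of fixed arity raises the total level by at most a constant.

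Choose a twisted complex $T$ which has the object corresponding to $E$ as a direct summand, and let $\cE=\End(T)$. The operations on $\cE$, and the map $\OC$ on Hochschild chains of $\cE$, are obtained by inserting the differential of $T$. For a fixed arity the number of insertions is bounded. So these operations also raise the total level by at most a constant depending on the arity.

The inclusion of the summand gives a non-unital $A_\infty$ morphism $\Psi:E\to\cE$, and $\OC\circ\Psi_*$ is the isomorphism $HH_*(E)\cong SH(X)$. Let $\Phi:R\to\cE$ be the restriction of $\Psi$. The image of $c$ in $HH_*(R,\cE)$ is represented by a finite sum of terms
\[\epsilon\otimes r_1\otimes\dots\otimes r_k,\qquad\epsilon\in\cE,\ r_i\in R.\]
Let $\mathcal S$ be the finite set of all consecutive subwords of the words $r_1\cdots r_k$ which occur, including the empty word.

Each $t_i$ is a Hochschild cocycle of $R$ with values in $E$, and multiplication by $t_i$ is the cap product with it. Let $\tau_i\in C^*(R,\cE)$ be its image under $\Psi$. Cap products are natural on homology. So the image of $c\cdot t_{i_1}\cdots t_{i_j}$ is represented by capping our chain successively with $\tau_{i_1},\dots,\tau_{i_j}$.

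Consider the cap product of $\epsilon\otimes s$ with $\tau_i$, where $s\in\mathcal S$. Each term applies one operation $\mu^d$ to $\epsilon$, one value of $\tau_i$ and some values of $\Phi$. These values are taken on disjoint blocks of letters from the two ends of $s$, and the unused middle block is kept. The result is therefore again a sum of terms $\epsilon'\otimes s'$ with $s'\in\mathcal S$. The arity $d$ is bounded, and only finitely many values of $\tau_i$ and $\Phi$ ever occur. Hence the level of $\epsilon'$ exceeds that of $\epsilon$ by at most a constant.

After $j$ steps all coefficients have level at most $C(j+1)$. Finally we apply $\Phi$ to the remaining letters and then apply $\OC$. This has bounded arity and adds one more constant.
\end{proof}

\section{Hochschild homology calculations}\label{sec:hochschild}

\subsection{Finiteness}

Call an algebra \emph{dominated} if it is a homotopy retract of a finite one. Smooth proper algebras are dominated \cite[Section 2]{TV}. The algebra $\Q[x]$ is finite, and so is the first Weyl algebra, which has the model $\Q\langle z,\partial,h\rangle$ with $dh=[\partial,z]-1$. A tensor product of finite algebras is finite, with one extra generator for each pair of generators. So dominated algebras are closed under tensor product. The next lemma is Mather's trick \cite{Ma}.

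\begin{lemma}\label{lem:mather}
If $S$ is dominated, then every crossed product $S\rtimes_\sigma\Z$ is finite. The generator of $\Z$ may have any even degree.
\end{lemma}

\begin{proof}
For an endomorphism $\varphi$ of $S$, let $S_\varphi$ be the algebra whose modules are $S$-modules $N$ with an isomorphism $N\cong\varphi^*N$ of the given degree. If $S$ is finite with generators $x_i$, then $S_\varphi$ is finite. Indeed we adjoin a generator $t$, a homotopy between $tx_i$ and $\varphi(x_i)t$ for each $i$, and finitely many generators which invert $t$.

Given $f:S\to S'$ and $g:S'\to S$ we have $S_{gf}\simeq S'_{fg}$. This is because modules over either algebra are pairs $(N,N')$ with isomorphisms $N\cong f^*N'$ and $N'\cong g^*N$, one of them of the given degree. Choose $S'$ finite and $g_0f\simeq\mathrm{id}$, and take $g=\sigma g_0$.
\end{proof}

The groups $\Sigma$ and $G$ are iterated extensions of $\Z$. The algebras $A_0$ and $\End(\Q\oplus\Q[1])\otimes\K[x,w]$ are dominated. Hence $A$ and $R'$ are finite.

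We will use the standard description of Hochschild (co)homology of a crossed product. It is the (co)homology of the group with coefficients in the sum, over all group elements $g$, of the $g$-twisted Hochschild complexes.

\subsection{The algebra $R$}

\begin{proof}[Proof of Lemma \ref{lem:R}]
The field $\K$ is central in $R$ and separable over $\Q$, so we may compute over $\K$. Let $S=\K[x,w]$ and $\omega^{-1}=S\cdot\partial_x\wedge\partial_w$. The diagonal bimodule of $R$ is induced from the module $S$ over $S^e\rtimes\Sigma$. We have $\Theta_S=\omega^{-1}[-2]$, and $\Sigma$ is the fundamental group of a closed orientable aspherical $3$-manifold. Therefore
\[\Theta_R\cong(\omega^{-1}\rtimes\Sigma)[-5],\qquad\Theta_R^{\otimes j}\cong(\omega^{-j}\rtimes\Sigma)[-5j].\]

No element $g\neq1$ of $\Sigma$ has a fixed point in the affine plane. So its graph misses the diagonal, and the $g$-twisted complex is acyclic. For $g=1$ we use the Hochschild--Kostant--Rosenberg theorem and Poincar\'e duality for $\Sigma$. It remains to compute $H^*(\Sigma;\Omega^*_S\otimes\omega^{-j})$.

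First take cohomology of the lattice $\Z[\varrho]=\Z\oplus\Z\varrho$. The operator $f(x)\mapsto f(x+1)-f(x)$ on $\K[x]$ is onto with kernel $\K$. It follows that $H^*(\Z[\varrho];\K[x])$ is one dimensional in degrees $0$ and $1$ and zero otherwise. It also follows that $H^1$ is a quotient of $\Hom(\Z[\varrho],\K)$. The latter is spanned by the inclusion and its Galois conjugate $\eta$. The inclusion is the coboundary of $x$, so $H^1$ is spanned by $\eta$.

Pullback by $(x,w)\mapsto(\varrho x,w+1)$ multiplies $dx$ by $\varrho$, and multiplies both $\eta$ and $\partial_x\wedge\partial_w$ by $\varrho^{-1}$. Thus for $a,b,c\in\{0,1\}$ it acts on
\[\K[w]\cdot\eta^a\,dx^b\,dw^c\otimes(\partial_x\wedge\partial_w)^j\]
as $\varrho^{b-a-j}$ times the shift $w\mapsto w+1$. If $b-a\neq j$, this operator minus the identity is bijective. If $b-a=j$, it is onto with one dimensional kernel. So the cohomology is finite dimensional for every $j$, and zero for $j\geq2$.
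\end{proof}

\subsection{The algebra $B_P$}

\begin{proof}[Proof of Lemma \ref{lem:B}]
\emph{Step 1: $HH_*(A)$ and $HH^*(A)$ are finite dimensional.} Let $g\neq1$. There is a coordinate $z_i$ with $g^*z_i=z_i+c$ and $c\neq0$. To see this, use a non-zero $\ell$-coordinate of $g$ if there is one; otherwise $g$ acts as a translation.

The $g$-twisted Hochschild (co)homology of $\cD$ is the Koszul complex of the commuting operators $u\mapsto fu-u\,g^*f$, where $f$ runs over the generators of $\cD$. For $f=z_i$ this operator is $\mathrm{ad}_{z_i}-c$. It is invertible because $\mathrm{ad}_{z_i}$ is locally nilpotent. So only $g=1$ contributes. The Hochschild (co)homology of $A_0$ is finite dimensional and $G$ is polycyclic, which proves the claim. Since $HH_*(B)=HH_*(A)\oplus\Q$, we obtain (1).

\emph{Step 2: the groups $\Ext_A(M,M)$.} We have
\[\Ext_A(M_i,M_j)=\bigoplus_{g\in G}\Ext_{A_0}(N_i,gN_j),\]
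where the summand for $g$ is shifted by $2\ell_1(g)$.

The module $g\delta$ is a delta function module at a point which is non-zero if $g\neq1$. So $\Ext(\delta,g\delta)$ is zero for $g\neq1$, and it is $\Q$ for $g=1$. The same holds for $\delta'$, by Fourier transform. Hence $\Ext_A(M_i,M_i)$ is finite dimensional for $i=1,2$.

On the other hand, $\Ext(\delta',g\delta)$ and $\Ext(g\delta,\delta')$ are one dimensional and lie in degree $e$, for every $g$. The complex $\Hom(\cone\tilde P,\cO_{gp})$ is $\Q\to\Q$, with differential multiplication by $\tilde P(g)$. The complex of morphisms in the other direction is its dual up to shift. So each solution $g$ contributes two dimensions to each of $\Ext_A(M_2,M_1)$ and $\Ext_A(M_1,M_2)$, in degrees within a constant of $\pm2\ell_1(g)$. Nothing else contributes.

\emph{Step 3.} Let $e_A,e_0\in B$ be the two diagonal idempotents. For a $B$-bimodule $N$ there is a triangle, natural in $N$,
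\begin{equation}\label{eq:happel}
\Hom_{B^e}(B,N)\to\Hom_{A^e}(A,e_ANe_A)\oplus e_0Ne_0\to\Hom_A(M,e_ANe_0).
\end{equation}
Take $N=B$. By Step 1, the connecting map $\Ext_A^*(M,M)\to HH^{*+1}(B)$ has finite dimensional kernel and cokernel. Together with Step 2 this gives (2).

\emph{Step 4.} Let $\iota\in\cA$ be the idempotent corresponding to $\cO$. The Koszul resolution of $\delta'$ gives a projective resolution of $N_2$ of length $e+1$, whose last term is $A_0\iota$. The inclusion of this term in $A$ defines a class $\xi_0\in\Ext^{e+1}_A(M_2,A)$.

Let $y\in\iota N_1\subset M_1$ be the tensor product of a basis vector of $\iota\cO_p$ with the generator of $\delta$. The map $A\to M_1$, $a\mapsto agy$, sends $\xi_0$ to the class of $gy$ in the top cohomology $\Ext^{e+1}_{A_0}(N_2,gN_1)$. The generator of a delta function module spans its quotient by the images of the $\partial_i$. So this class is non-zero when $\tilde P(g)=0$. Different solutions $g$ give classes in different summands.

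Now take $N=B\otimes B$ in \eqref{eq:happel}. Then $e_ANe_0$ contains $A\otimes e_0$, so the connecting map sends $\xi_0\otimes e_0$ to a class $\xi\in H_*(\Theta_B)$. The class of $\xi\cdot gy$ in $HH_*(B,\Theta_B)=HH^{-*}(B)$ is the image of $\xi$ under the bimodule map $B\otimes B\to B$ with $1\otimes1\mapsto gy$. By naturality of \eqref{eq:happel}, this is the image under the connecting map of the class just computed. Step 3 now gives (3).
\end{proof}

\section{Grid systems}\label{sec:grids}

The aim of this section is to prove Theorem \ref{thm:grids}. Write $h^p\in\Fun(\cG,\sV)$ for the object which corepresents evaluation at $p$. A \emph{functional} is a functor $\Hom(E,-)$ with $E$ compact in $\Fun(\cG,\sV)$, or its restriction to $\cC(\fF)$. Every compact $E$ is an iterated cone of shifts of the $h^p$.

The total fiber on a cell is a functional. So $\cC(\fF)$ is the orthogonal complement of finitely many compact objects. Let $\mathcal T$ be the thick subcategory which they generate. The Verdier quotient of the compact objects by $\mathcal T$ is a dense full triangulated subcategory of the compact objects of $\cC(\fF)$ \cite{Ne}. By \cite{Th}, its $K_0$ injects into that of the compact objects of $\cC(\fF)$, and it contains every compact object whose class is zero. In particular, the fiber of a natural transformation between functionals on $\cC(\fF)$ is again a functional.

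\subsection{Operations on grid systems}

\begin{enumerate}
\item[(a)] \emph{Constant directions.} Multiply $\cG$ by another grid, and require all edges in the new directions to be isomorphisms.

\item[(b)] \emph{A zero layer.} Pass to $[1]\times\cG$. Put the old conditions on layer $1$ and require layer $0$ to vanish. The new grid has a least vertex $\hat0$ at which all our functors are zero.

\item[(c)] \emph{A limit layer.} Let $Q\subset\cG$ be a subposet. Pass to $[1]\times\cG$ and put the old conditions on layer $0$. For $x\in Q$ impose the edge $(0,x)<(1,x)$. For $x\notin Q$ impose the largest cell in layer $1$ whose least vertex is $(1,x)$.

This last condition says that $F(1,x)\to\lim_{y>x}F(1,y)$ is an isomorphism. By descending induction, layer $1$ is the right Kan extension of the restriction of layer $0$ to $Q$. In particular the value at its least vertex is $\lim_QF$.

\item[(d)] \emph{A cone layer.} Let $x\in\cG$. Pass to $[1]\times\cG$ and put the old conditions on layer $1$. Require layer $0$ to vanish outside $\{y\geq x\}$, and require its edges inside this set to be isomorphisms. The new category consists of triples $(F,V,V\to F(x))$.
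\end{enumerate}

Operations (a)--(c) do not change $\cC(\fF)$. Their new conditions express each new vertex in terms of old ones, so they do not change $\kappa(\fF)$ either. The class of a new vertex in $\kappa(\fF)$ is the class of the functional given by evaluation there.

The \emph{order dimension} of a finite poset is the least dimension of a grid containing it as a subposet. Suppose $u:U\to\cG$ is monotone and $U$ has order dimension $k$. Apply (a), and then apply (c) to the graph of $u$. This makes $\lim_UF\circ u$ the value at a vertex, at the cost of $k+1$ dimensions.

\subsection{Functionals as limits}

A \emph{labelled poset} is a finite poset $U$ with a monotone map $u:U\to\{\hat0\}\cup\cG$ such that $u^{-1}(\hat0)$ is contractible. Let $U_p=\{x:u(x)\leq p\}$, and let $E_U(p)$ be the reduced rational chain complex of $U_p$. If we extend $F$ by $F(\hat0)=0$, then
\[\lim_UF\circ u=\Hom(E_U,F).\]
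Indeed the left Kan extension along $u$ of the constant functor is $p\mapsto C_*(U_p)$, and the contribution of $\hat0$ vanishes.

There are two constructions on labelled posets.

\emph{Suspension} adds two incomparable elements labelled $\hat0$ below all of $U$. It replaces $E_U$ by $E_U[1]$.

For a monotone map $\varphi:S\to U_p$, the \emph{mapping cone} is $U\sqcup S\sqcup\{*\}$. Here each $s\in S$ is placed above $\varphi(s)$ and above $*$, and all new elements are labelled $p$. If $S$ has the homotopy type of a $j$-sphere, this replaces $E_U$ by the cone of the map $h^p[j]\to E_U$ given by $\varphi_*[S]$.

\begin{lemma}\label{lem:labelled}
Every compact $E$ is a shift of some $E_U$. Hence, after operations (a)--(c), any given functional is a shift of evaluation at a vertex.
\end{lemma}

\begin{proof}
We induct on the number of cones used to build $E$, starting from a point labelled $\hat0$. Suppose $E$ is the cone of a class in $H_j(E_U(p))$. After suspending, we may assume that $j\geq2$ and that $U_p$ is a simply connected suspension. Such a space is rationally a wedge of spheres, so a non-zero multiple of our class is spherical. By simplicial approximation, this multiple is represented by a monotone map from the face poset of a triangulated sphere. Take its mapping cone. Rescaling a class does not change its cone.
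\end{proof}

\subsection{Proof of Theorem \ref{thm:grids}}

\begin{proof}[Proof of part (1)]
We induct on the number of generators of $A$. We also show that the forgetful functor $\Mod A\to\sV$ is evaluation at a vertex, and that every vertex has class a multiple of $[A]$ in $K_0(\Perf A)$. The induction starts with $A=\Q$ and a one-point grid.

Let $A'$ be obtained from $A$ by adjoining a generator whose differential is a cycle $z$ of degree $j$. An $A'$-module is an $A$-module $N$ with a null-homotopy of $z:N[j]\to N$. Equivalently, it is an $A$-module with a section of the map
\[\Phi(N):=\fib(z)\to N[j].\]
Since $\Phi$ is a functional, we can make $\Phi[s]$ a vertex for some $s$. Apply (d) to obtain the category of triples $(N,V,V\to\Phi(N)[s])$. The fiber of the composite $V\to N[j+s]$ is a functional on this category. Make it a vertex and require it to vanish. The resulting category is $\Mod A'$.

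The forgetful functor is still evaluation at the same vertex. Every vertex functional is obtained from it by shifts and fibers, so the inductive claims persist.

Now suppose that $[A]=0$. Then all vertices have class zero, so the Verdier quotient by $\mathcal T$ has $K_0=0$. Hence the free abelian group on $\cG$ is generated by the classes of finitely many objects of $\mathcal T$. Make each of the corresponding functionals a vertex and require it to vanish. These conditions already hold on $\cC(\fF)$, so the category is unchanged. But now $\kappa(\fF)=0$.
\end{proof}

\begin{proof}[Proof of part (2)]
Start from a grid system for $\Mod A$. The modules $M',L,L'$ corepresent functionals, since their classes vanish. By Lemma \ref{lem:labelled} we may assume that $L$ is the image of a shift of some $h^p$. Morphisms in a Verdier quotient are roofs. So we can choose a lift of $L'$ such that a basis $f_1,\dots,f_b$ of $W$ lifts to morphisms from this shift of $h^p$. Represent the sum of this lift and a lift of $M'$ by a labelled poset $U$. After suspension, non-zero multiples of the $f_i$ are represented by maps $S^j\to U_p$ with $j\geq2$.

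Let $Y$ be a triangulated wedge of $b$ circles and let $S$ be a triangulated $(j-2)$-sphere. Then the join $Y*S$ is homotopy equivalent to a wedge of $b$ spheres of dimension $j$. The maps above are represented by a monotone map from the face poset of a subdivision of $Y*S$ to $U_p$. Attach the double mapping cylinder of this map and the carrier map to the face poset of $Y*S$, with all new elements labelled $p$. This does not change $E_U$. Now the face poset of $Y*S$ itself lies in $U_p$. So far nothing depends on $f$.

Let $f\in W$. A non-zero multiple of $f$ is an integer combination of the chosen multiples of the $f_i$. It is therefore represented by a simplicial map $Z*S\to Y*S$, induced by a closed edge path $Z\to Y$, where $Z$ is a polygon. Let $S_f$ be the face poset of $Z*S$, let $\varphi:S_f\to U_p$ be the resulting map, and let $U_f$ be its mapping cone. Then $U_f$ represents $M'\oplus\cone f$ up to shift.

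We claim that the order dimension of $U_f$ is bounded independently of $f$. Let a superscript $+$ denote adjoining a least element $\bot$. Then $U_f$ embeds in $U^+\times S_f^+\times[1]$ by
\[x\mapsto(x,\bot,0),\qquad s\mapsto(\varphi(s),s,1),\qquad *\mapsto(\bot,\bot,1).\]
Moreover $S_f^+$ is the product of the face posets of $Z$ and $S$, each with a least element adjoined. For a polygon of any length this poset has order dimension $3$. This proves the claim.

So a shift of $\Hom_A(M'\oplus\cone f,-)$ becomes a vertex at a bounded cost in dimension. Operation (d) then gives $\Mod A[M'\oplus\cone f]$, because the shift can be absorbed into $V$. Finally use (a) to make all the dimensions equal.
\end{proof}

\section{Weinstein domains from grid systems}\label{sec:geometry}

\subsection{Ribbons of cubical Legendrians}

Fix an integer $L\geq2$ and let $T^d=(\R/2\pi L\Z)^d$. On $S^*T^d=\{|p|=1\}$ put
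\[\chi_j=\sin^2(q_j/2),\qquad\psi=\sum p_j^2\chi_j.\]
The set $\{\psi=0\}$ is the union of the unit conormals to the faces of the cubical decomposition with vertices $(2\pi\Z)^d$. We divide it into open cells as follows. For each $j$ we specify either an open edge containing $q_j$, in which case $p_j=0$, or a vertex $q_j$ together with the sign of $p_j$ in $\{-,0,+\}$. The \emph{center} of a cell is its point with $q\in(\pi\Z)^d$ at which all non-zero $p_j$ have the same absolute value.

\begin{lemma}\label{lem:ribbon}
Every closed union of cells $\Lambda\subset\{\psi=0\}$ is the core of a Weinstein domain which lies in a real analytic hypersurface of $S^*T^d$ and has Liouville form $\sum p_jdq_j$.
\end{lemma}

\begin{proof}
Let $\varepsilon=1/100$ and $h=h_0+\varepsilon h_1$, where
\[h_0=\sum p_j\sin q_j,\qquad h_1=|p|^{-2}\sum p_j^3\sin q_j.\]
Let $F=\{|p|=1,\ h=0,\ \psi\leq1/4\}$. Put $\beta_j=(1+\varepsilon p_j^2)\cos q_j$ and $\bar\beta=\sum p_j^2\beta_j$. On $F$ we have $1-2\psi-\varepsilon\leq\bar\beta\leq1+\varepsilon$, so $a:=1/\bar\beta$ lies between $1/2$ and $3$. Up to sign, $\bar\beta$ is the Poisson bracket of $h$ and $|p|$. Hence $F$ is a symplectic hypersurface. Its Liouville field is $Z=\sum p_j\partial_{p_j}+aX_h$, which is given by
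\[\dot q_j=a\big((1+3\varepsilon p_j^2)\sin q_j-2\varepsilon p_jh_1\big),\qquad\dot p_j=ap_j(\bar\beta-\beta_j).\]

We estimate the derivatives of three functions. First,
\begin{align*}
X_{h_0}\psi&=2\sum p_j^2\chi_j^2\geq0,\\
X_{h_1}\psi&=-2\sum p_j^4\chi_j\cos q_j+\tfrac32\sum p_j^4\sin^2q_j-h_1^2\geq-6\psi.
\end{align*}
So $Z\psi\geq2\psi-6a\varepsilon\psi\geq\psi$.

Second, let $\mu=\sum\chi_j$. Since $h_0=-\varepsilon h_1$ on $F$,
\[Z\mu=\tfrac a2\sum(1+3\varepsilon p_j^2)\sin^2q_j+a\varepsilon^2h_1^2\geq\tfrac a2\sum\sin^2q_j.\]

Third, let $\nu=\sum p_j^4$ and $V=\sum p_j^2(p_j^2-\nu)^2$. Substituting $\cos q_j=1-2\chi_j$ gives
\[-Z\nu=4a\sum p_j^2(p_j^2-\nu)\beta_j\geq4a(\varepsilon V-3\psi).\]

Let $b=8d+40$ and $\varphi=b\psi+\mu-\nu$. Then
\[Z\varphi\geq c\Big(\psi+\sum\sin^2q_j+V\Big)\]
for some $c>0$. The right hand side vanishes only at the centers. Near each center it is bounded below by a positive multiple of the squared distance. Both $Z$ and $d\varphi$ vanish at the centers. It follows that they are non-degenerate there and that $Z$ is gradient-like for $\varphi$.

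We have $\varphi\leq d$ where $\psi=0$, and $\varphi\geq b/4-1$ where $\psi=1/4$. So $\{\varphi\leq b/8\}\subset F$ is a Weinstein domain. Because $Z\psi\geq\psi$, its core is $\{\psi=0\}$.

Each cell is invariant under $Z$. On a cell, each $q_j$ which lies in an edge tends to the midpoint of that edge. The non-zero momenta satisfy $\frac d{dt}\log|p_j/p_l|=-a\varepsilon(p_j^2-p_l^2)$, so their absolute values become equal. Hence each cell is the stable manifold of its center.

Since $\Lambda$ is closed, no trajectory runs from a center outside $\Lambda$ to a center in $\Lambda$. By \cite[Theorem 4.1]{Mi} we can reorder the critical values, keeping $Z$ fixed, so that the centers in $\Lambda$ come first. The corresponding sublevel set is the required domain.
\end{proof}

\subsection{Microsheaves}

We use the sheaf of categories $\msh_\LL$ of microsheaves supported on a closed conic subanalytic Lagrangian $\LL\subset T^*M$. We need the following facts.
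\begin{enumerate}
\item[(M1)] Its global sections are the sheaves $\Sh_\LL(M)$ with microsupport in $\LL$. It is constructible, its restriction functors have both adjoints, and its sheaf of morphisms is $\mu hom$ (see \cite[Section 2]{KL2} and \cite[Chapter 6]{KS}).
\item[(M2)] (Stabilization.) Extension by zero from $M$ to $M\times T^k$ identifies $\msh_{\LL\times T_0^*T^k}$ with the pullback of $\msh_\LL$ to $\LL\times\R^k$ (see \cite[Section 6.6]{KS}, \cite{NS} and \cite[Section 3]{KL2}).
\item[(M3)] If $X\subset S^*M$ is an analytic Weinstein hypersurface with subanalytic core $\Lambda$, then $\Perf\cW(X)^{op}$ is the category of compact objects of $\msh_\Lambda(\Lambda)$ \cite[Theorem 1.4]{GPS}. Gradings and signs come from the polarization by cotangent fibers.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:realize}]
\emph{Step 1: the skeleton.} Let the grid be $\cG=\prod[m_i]$ and take $L\geq m_i+2$ for all $i$. In $T^*T^1$ put
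\[\LL_m=\big([0,2\pi(m+1)]\times\{0\}\big)\cup\bigcup_{i=0}^{m+1}\{2\pi i\}\times\R_{\leq0}.\]
A sheaf with microsupport in $\LL_m$ is the same as a diagram $F_0\to\dots\to F_m$, where $F_i$ is its stalk on the $i$-th edge. Its microstalk on the $i$-th ray is $\fib(F_{i-1}\to F_i)$, with $F_{-1}=F_{m+1}=0$. So each edge or ray of $\LL_m$ corresponds to a cell of $[m]$, the two outer rays corresponding to the end vertices. Every cell occurs.

Let $\LL_0=\prod\LL_{m_i}\subset T^*T^r$. Then $\cC_0:=\Sh_{\LL_0}(T^r)=\Fun(\cG,\sV)$. Each top dimensional cell of $\LL_0$ corresponds to a cell of $\cG$, and its microstalk is a shift of the total fiber on that cell. Let $\LL$ be the closure of the union of the top cells which do not correspond to members of $\fF$. The microsupport of a constructible sheaf is the closure of the locus of non-zero microstalks, so $\Sh_\LL(T^r)=\cC(\fF)$.

Let $k=n+1-r\geq3$. Let $\Lambda\subset\Lambda_0\subset S^*T^{r+k}$ be the Legendrians at infinity of $\LL\times T^*_0T^k$ and $\LL_0\times T_0^*T^k$. Let $X$ be the Weinstein domain with core $\Lambda$ given by Lemma \ref{lem:ribbon}. It has dimension $2n$, and $TX\oplus\C$ is trivialized by the coordinates on $T^*T^{r+k}$.

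\emph{Step 2: the top cohomology.} The part of $\LL$ in the zero section has dimension at most $r<n$. Therefore
\[H^n(X;\Z)=H^n(\Lambda;\Z)=H_c^{n+1}(\LL\times\R^k;\Z)=H^r_c(\LL;\Z).\]
The group $H^1_c(\LL_m;\Z)$ is free on the edges, and the class of the $i$-th ray is the difference of the two adjacent edges. So $H^r_c(\LL_0;\Z)$ is the free abelian group on $\cG$, and each top cell is, up to sign, the alternating sum of the vertices of its grid cell. Deleting a top cell kills its class. Hence $H^r_c(\LL;\Z)=\kappa(\fF)$.

\emph{Step 3: microsheaves on $\Lambda_0$.} Let $\cC_\infty$ be the sections of $\msh_{\LL_0}$ over the complement of the zero section. Let $\rho:\cC_0\to\cC_\infty$ be restriction, with left adjoint $\rho^l$. Cover $\Lambda_0$ by the two open sets on which the $T^k$ covector, respectively the $T^r$ covector, is non-zero. By (M2),
\[\msh_{\Lambda_0}(\Lambda_0)=\Fun(S^{k-1},\cC_0)\times_{\Fun(S^{k-1},\cC_\infty)}\cC_\infty.\]

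The algebra $C_*(\Omega S^{k-1};\Q)$ is free on one generator of degree $k-2$. So this is the category of $F\in\cC_0$ with a map $F[k-2]\to F$ and a null-homotopy of its image under $\rho$. By adjunction it is the category of $F\in\cC_0$ with a map
\[\mathcal N(F)[k-2]\to F,\qquad\mathcal N:=\cone(\rho^l\rho\to\mathrm{id}).\]

We now identify $\mathcal N$. Let $F,F'\in\cC_0$ have finite dimensional stalks, and let $F^\vee=\mathcal Hom(F,\Q)$. Sato's triangle \cite[Sections 4.3--4.4]{KS} and Verdier duality give natural isomorphisms
\begin{align*}
\Hom(\mathcal NF,F')&=\fib\big(\Hom(F,F')\to\Hom(\rho F,\rho F')\big)\\
&=\Gamma(T^r,F^\vee\otimes F')=\Hom(F',F[r])^*.
\end{align*}
Let $I$ be the incidence algebra of $\cG$, so that $\cC_0=\Mod I$. It is finite dimensional and smooth, so $\Theta_I$ is its inverse Serre functor. Taking $F'$ injective shows that $\mathcal NF$ has finite dimensional stalks, and the formula then gives $\mathcal N\cong\Theta_I[r]$. Since $r+k-2=n-1$, the category $\msh_{\Lambda_0}(\Lambda_0)$ consists of $F\in\cC_0$ with a map $\Theta_I\otimes_IF[n-1]\to F$.

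\emph{Step 4: microsheaves on $\Lambda$.} By (M2), the object determined by $F$ is supported on the part at infinity of $SS(F)\times T_0^*T^k$. So it is supported on $\Lambda$ exactly when $F\in\cC(\fF)$.

Write $\cC(\fF)=\Mod I'$, where $I\to I'$ is the derived localization. Then $I'\otimes_II'=I'$. Duals of perfect bimodules commute with base change, so $\Theta_{I'}=I'\otimes_I\Theta_I\otimes_II'$. Hence for $F\in\Mod I'$, a map $\Theta_I\otimes_IF[n-1]\to F$ is the same as a map $\Theta_{I'}\otimes_{I'}F[n-1]\to F$. This shows that
\[\msh_\Lambda(\Lambda)\simeq\Mod\Pi_n(I')\simeq\Mod\Pi_n(A).\]
The theorem now follows from (M3).
\end{proof}

\begin{thebibliography}{CDGG}

\bibitem[AS1]{AS1} M. Abouzaid and P. Seidel, \emph{An open string analogue of Viterbo functoriality}, Geom. Topol. 14 (2010).

\bibitem[AS2]{AS2} M. Abouzaid and P. Seidel, \emph{Altering symplectic manifolds by homologous recombination}, arXiv:1007.3281.

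\bibitem[CDGG]{CDGG} B. Chantraine, G. Dimitroglou Rizell, P. Ghiggini and R. Golovko, \emph{Geometric generation of the wrapped Fukaya category of Weinstein manifolds and sectors}, Ann. Sci. \'Ec. Norm. Sup\'er. 57 (2024).

\bibitem[CE]{CE} K. Cieliebak and Y. Eliashberg, \emph{From Stein to Weinstein and back}, AMS Colloquium Publications 59, 2012.

\bibitem[CK]{CK} L. C\^ot\'e and Y. B. Kartal, \emph{Categorical filtrations via localization and invariants of symplectic manifolds}, arXiv preprint.

\bibitem[Ef]{Ef} A. Efimov, \emph{Wall finiteness obstruction for DG categories}, arXiv:2308.06653.

\bibitem[Ga1]{Ga1} S. Ganatra, \emph{Symplectic cohomology and duality for the wrapped Fukaya category}, arXiv:1304.7312.

\bibitem[Ga2]{Ga2} S. Ganatra, \emph{Categorical non-properness in wrapped Floer theory}, arXiv:2104.06516.

\bibitem[GPS]{GPS} S. Ganatra, J. Pardon and V. Shende, \emph{Microlocal Morse theory of wrapped Fukaya categories}, Ann. of Math. 199 (2024).

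\bibitem[GS]{GS} B. Gammage and V. Shende, \emph{Mirror symmetry for very affine hypersurfaces}, Acta Math. 229 (2022).

\bibitem[JM]{JM} J. P. Jones and Y. Matiyasevich, \emph{Register machine proof of the theorem on exponential Diophantine representation of enumerable sets}, J. Symbolic Logic 49 (1984).

\bibitem[KS]{KS} M. Kashiwara and P. Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

\bibitem[Ke]{Ke} B. Keller, \emph{Deformed Calabi--Yau completions}, J. Reine Angew. Math. 654 (2011).

\bibitem[KL1]{KL1} C. Kuo and W. Li, \emph{Spherical adjunction and Serre functor from microlocalization}, arXiv:2210.06643.

\bibitem[KL2]{KL2} C. Kuo and W. Li, \emph{Duality and kernels in microlocal geometry}, arXiv:2405.15211.

\bibitem[LS]{LS} O. Lazarev and Z. Sylvan, \emph{Prime-localized Weinstein subdomains}, Geom. Topol. 27 (2023).

\bibitem[LU]{LU} Y. Lekili and K. Ueda, \emph{Homological mirror symmetry for Milnor fibers of simple singularities}, Algebr. Geom. 8 (2021).

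\bibitem[Ma]{Ma} M. Mather, \emph{Counting homotopy types of manifolds}, Topology 4 (1965).

\bibitem[Mat]{Mat} Y. Matiyasevich, \emph{The existence of non-effectivizable estimates in the theory of exponential Diophantine equations}, Zap. Nauchn. Sem. LOMI 40 (1974).

\bibitem[McL1]{McL1} M. McLean, \emph{The growth rate of symplectic homology and affine varieties}, Geom. Funct. Anal. 22 (2012).

\bibitem[McL2]{McL2} M. McLean, \emph{Computability and the growth rate of symplectic homology}, arXiv:1109.4466.

\bibitem[Me]{Me} T. Meyerovitch, \emph{Growth-type invariants for $\Z^d$ subshifts of finite type and arithmetical classes of real numbers}, Invent. Math. 184 (2011).

\bibitem[Mi]{Mi} J. Milnor, \emph{Lectures on the $h$-cobordism theorem}, Princeton University Press, 1965.

\bibitem[MS]{MS} E. Murphy and K. Siegel, \emph{Subflexible symplectic manifolds}, Geom. Topol. 22 (2018).

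\bibitem[Ne]{Ne} A. Neeman, \emph{The connection between the $K$-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel}, Ann. Sci. \'Ec. Norm. Sup\'er. 25 (1992).

\bibitem[NS]{NS} D. Nadler and V. Shende, \emph{Sheaf quantization in Weinstein symplectic manifolds}, arXiv:2007.10154.

\bibitem[RS]{RS} A. Ritter and I. Smith, \emph{The monotone wrapped Fukaya category and the open-closed string map}, Selecta Math. 23 (2017).

\bibitem[Se]{Se} P. Seidel, \emph{A biased view of symplectic cohomology}, arXiv:0704.2055.

\bibitem[Th]{Th} R. Thomason, \emph{The classification of triangulated subcategories}, Compositio Math. 105 (1997).

\bibitem[TV]{TV} B. To\"en and M. Vaqui\'e, \emph{Moduli of objects in dg-categories}, Ann. Sci. \'Ec. Norm. Sup\'er. 40 (2007).

\bibitem[ZW]{ZW} X. Zheng and K. Weihrauch, \emph{The arithmetical hierarchy of real numbers}, Math. Log. Q. 47 (2001).

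\end{thebibliography}

\end{document}
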